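# The global Gan–Gross–Prasad conjecture for Fourier–Jacobi periods on symplectic and metaplectic groups

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $F$ be a number field, $\mathbb A$ its ring of adeles and $\psi$ a non-trivial character of $F\backslash\mathbb A$. Let $W\subset V$ be non-zero symplectic spaces over $F$. Let $G$ and $H$ be groups attached to $V$ and $W$, one symplectic and the other metaplectic. The complement of $W$ determines a unipotent subgroup $\exp\mathfrak n$ of $G$, and a Weil representation $\nu$ of $R=H\ltimes\exp\mathfrak n$ realized by theta series $\theta_\Phi$ (see 1.2). For irreducible cuspidal representations $\pi$ of $G(\mathbb A)$ and $\rho$ of $H(\mathbb A)$, the Fourier–Jacobi period is
$$\mathcal P(\varphi,\Phi,\varphi')=\int_{R(F)\backslash R(\mathbb A)}\varphi(nh)\,\overline{\theta_\Phi(nh)\varphi'(h)}\,dn\,dh,\qquad \varphi\in\pi,\ \varphi'\in\rho .$$
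Let $m(\pi_v,\rho_v)$ be the dimension of the corresponding space of local invariant forms. We view generic Arthur parameters as isobaric representations of general linear groups.

**Theorem 1.** *Suppose that $\pi$ has a generic parameter $\tau$, and that $\rho$ is tempered at every place, with parameter $\sigma$. Then $\mathcal P\ne0$ if and only if $m(\pi_v,\rho_v)=1$ for all $v$ and $L(\frac12,\tau\times\sigma)\ne0$.*

**Corollary.** *Let $\tau,\sigma$ be generic parameters for $G,H$, with $\sigma$ tempered. Then $L(\frac12,\tau\times\sigma)\neq0$ if and only if some pair of cuspidal representations with these parameters has a non-zero period.*

These are Conjectures 26.1 and 24.1 of [GGP1] in the symplectic–metaplectic case, for all ranks and coranks. The one extra hypothesis is that $\rho$ is tempered, which is predicted by the Ramanujan conjecture. We do not remove it, and we do not prove the exact formula for $|\mathcal P|^2$ conjectured in [X].

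For unitary groups the conjectures have been proved by comparing relative trace formulas; see [BPCZ], [BLX] and their references. Such a comparison for orthogonal groups has been begun in [MaW]. For our groups, the implication from the period to the $L$-value goes back to [GJR] and [Y]. Xue [X] reduced certain cases, with ranks differing by at most one, to the orthogonal conjecture; this requires the non-vanishing of a global theta lift. The new part of Theorem 1 is the implication from the $L$-value to the period. For Bessel periods, Jiang and Zhang [JZ] obtain that implication assuming that a Fourier coefficient of a residual representation is non-zero. We avoid such an assumption by descending twice from a larger group. This gives first a result of the kind predicted for non-tempered parameters in [GGP2].

**Theorem 2.** *Let $\rho$ and $\sigma$ be as in Theorem 1, and let $\tau$ be any generic parameter for $G$. There is a square-integrable automorphic representation $\Pi$ with Arthur parameter $(\tau,1)\boxplus(\sigma,2)$ whose period against $\rho$ is non-zero.*

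Here is the plan of the proof. We build from $\rho$ a residual representation $X$ with parameter $(\tau,2)\boxplus(\sigma,3)$. Two successive descents of $X$ are computed by a constant term. They are therefore non-zero and Eulerian, and $\Pi$ is found in the first descent. We then show that, if $m(\pi_v,\rho_v)=1$, then $\Pi_v$ is a Langlands quotient of $\sigma_v|\det|^{1/2}\rtimes\pi'_v$ with $\pi'_v$ in the packet of $\pi_v$. When $L(\frac12,\tau\times\sigma)\ne0$, this forces $\Pi$ to be residual, and its period unfolds to that of $\pi$.

The local statement is the main difficulty. It says that an explicit functional satisfies identities depending holomorphically on $\tau_v$. We prove them globally when the period is already known to be non-zero. We then approximate $\pi_v$ by local components of such representations. This is where we use Waldspurger's theorem that tempered intertwinings are integrals of matrix coefficients ([W1], Proposition 5.7).

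Several tools are borrowed. Descent and exchange of roots are due to Ginzburg, Rallis and Soudry [GRS], and we deform gradings as in [GGS]. Composition of descents is used in [GJS] to prove irreducibility. The action of $Mp_2$ in 2.6 is that of [JLS], and the explicit local functional follows [LM2]. The globalization follows [BS], [SV] and [ILM]. The argument by a double pole in 5.2 is Mœglin's [M].

Section 1 lists the results we quote. Section 2 treats Fourier coefficients and Section 3 Eisenstein series. Section 4 proves the local statement, and Section 5 the theorems.

## 1. Notation and known results

### 1.1. General notation

The *group of* a symplectic space $U$ is $Sp(U)$ (the linear case) or $Mp(U)$ (the metaplectic case). Functions and representations on $Mp(U)$ are genuine. We write $U_j$ for the sum of $U$ and $j$ hyperbolic planes. We write $G_j,H_j$ for the groups of $V_j,W_j$ of the same types as $G,H$. We put $[A]=A(F)\backslash A(\mathbb A)$. Functions on $[G]$ are smooth and of uniform moderate growth. At archimedean places, representations are smooth Fréchet representations and linear maps are continuous.

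Let $\omega$ be the Weil representation in which the Heisenberg group has commutator $\psi(\langle u,u'\rangle)$. The Siegel Levi subgroup acts on $\Phi\mapsto\Phi(0)$ by $\chi_\psi|\det|^{1/2}$. We write $\mu\rtimes\pi$ for normalized induction, twisted by $\chi_\psi$ in the metaplectic case, and normalize parameters accordingly. We put $\mu[s]=\mu|\det|^s$. The image of the standard intertwining operator on a standard module $I$ is denoted $J(I)$.

Identify $\mathfrak g=\mathfrak{sp}(U)$ with $\mathrm{Sym}^2U$ by $(uv)(w)=\langle v,w\rangle u+\langle u,w\rangle v$, and use the invariant form $(x,uv)=\langle u,xv\rangle$. If $\mathfrak u$ is a unipotent subalgebra and $x\in\mathfrak g(F)$ is orthogonal to $[\mathfrak u,\mathfrak u]$, the *coefficient* $(\mathfrak u,x)$ is
$$\varphi_{\mathfrak u,x}=\int_{[\exp\mathfrak u]}\varphi(u)\,\psi(-(x,\log u))\,du .$$

### 1.2. Chains and descent

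A *chain* of even length $m$ and sign $\gamma=\pm1$ is a symplectic space $C$ with a basis $(c_j)$, $j\in\frac12+\mathbb Z$, $|j|<m/2$, such that $\langle c_i,c_j\rangle=\delta_{i,-j}(-1)^{i-1/2}\gamma$. It carries the nilpotent element $f_C:c_j\mapsto c_{j-1}$.

Grade $C\oplus U$ by $\deg c_j=j$ and $\deg U=0$. Let $\mathfrak g$ be its Lie algebra and $\mathfrak n=\mathfrak g_{>0}$. Then $\mathfrak g_{1/2}=c_{1/2}U$. The group $\exp\mathfrak n$ has a unique irreducible representation $\nu$ on which $\mathfrak g_{\ge1}$ acts through $\psi((f_C,\cdot))$. It extends to $Mp(U)$, as $\omega$ if $\gamma=1$ and as $\bar\omega$ if $\gamma=-1$. We use the same $\nu$ when $C=0$.

We always take $\gamma=1$ when the group of $C\oplus U$ is metaplectic, and $\gamma=-1$ when it is linear. The *descent*
$$D(\varphi,\Phi)(h)=\int_{[\exp\mathfrak n]}\varphi(nh)\overline{\theta_\Phi(nh)}\,dn$$
is a function on the group of $U$ of the other type. If $U=W$, we write $B_\rho(\varphi,\Phi)$ for its orthogonal projection to $\rho$. Thus $\mathcal P\ne0$ means that $B_\rho\ne0$ on $\pi$. Also $m(\pi_v,\rho_v)=\dim\mathrm{Hom}_{R(F_v)}(\pi_v\otimes\bar\nu_v,\rho_v)$.

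### 1.3. Parameters and local multiplicities

A generic parameter for $Sp_{2k}$ is an isobaric sum, on $GL_{2k+1}$ and with trivial central character, of distinct orthogonal cuspidal representations. For $Mp_{2k}$ it is an isobaric sum, on $GL_{2k}$, of distinct symplectic ones. Write $\sigma=\boxplus\sigma_j$ on $GL_a$ and $\tau=\boxplus\tau_i$ on $GL_b$, and put
$$N=a+b=\dim V+\dim W+1=2n+1 .$$
Let $r_G=\wedge^2$ if $G$ is linear and $r_G=\mathrm{Sym}^2$ otherwise, and define $r_H$ likewise. Then $L(s,\sigma_j,r_G)$ and $L(s,\tau_i,r_H)$ have poles at $s=1$. We use the following results.

(1) ([Ar], [GI1].) Every discrete automorphic representation has an Arthur parameter, compatible with its Satake parameters at the odd unramified places. Those with a generic parameter are cuspidal and have multiplicity one. They are the members of the global $L$-packet selected by Arthur's multiplicity formula. (Like every use of [Ar], this depends on the twisted weighted fundamental lemma.)

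(2) The exponents of $\tau_v$ are at most $\frac12-\delta$ in absolute value, with $\delta>0$ depending only on $b$ [LRS]. So a member of its packet is a summand of some
$$\pi(z)=\delta_1[z_1]\times\dots\times\delta_k[z_k]\rtimes\pi_0,\qquad z\in\Omega=\{|\mathrm{Re}\,z_i|<\tfrac12\},$$
with $\delta_i,\pi_0$ in the discrete series. For every $z\in\Omega$, $\pi(z)$ is a direct sum of members of one packet, whose parameter we call $\tau(z)$ ([At], [GI1], [GI2]).

(3) (The local conjecture: [At], [CCZ], [C].) For such local parameters, $\sum m(\pi_v,\rho_v)=1$, the sum being over the two packets. The distinguished pair is given by the root numbers of [GGP1]. That recipe is unchanged when one adds $\mu\oplus\mu^\vee$ to a parameter. So if $m(\pi(z),\rho_v)\neq0$ for one $z\in\Omega$, this holds for all $z$, and it persists when $\rho_v$ is replaced by an irreducible tempered $\mu\rtimes\rho_v$.

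(4) ([X], §2.2.) For tempered representations, let $\mathcal L_{\pi_v,\rho_v}$ be the integral over $R(F_v)$ of a coefficient of $\pi_v\otimes\bar\nu_v\otimes\bar\rho_v$. At finite places it is defined by truncation, as in [W1] 5.1. For unramified data, unit spherical vectors and standard measures, it equals
$$\Delta_G\,\frac{L(\frac12,\tau_v\times\sigma_v)}{L(1,\tau_v,r_G)L(1,\sigma_v,r_H)},\qquad \Delta_G=\prod_{1\le i\le\dim V/2}\zeta_v(2i).$$

For Eisenstein series, including those on $Mp$, we refer to [MW], and to [BL] for smooth sections.

## 2. Fourier coefficients of small representations

In this section, descents from linear groups use chains of length $N-1$, and descents from metaplectic groups use chains of length $N+1$. These are the lengths that occur in the sequence
$$G_{a+N}\longrightarrow H_N\longrightarrow G_a\longrightarrow H .$$

### 2.1. Exchange of roots

Let $\mathfrak d=\mathfrak c\oplus\mathfrak x\oplus\mathfrak y$ be a unipotent subalgebra and $x\in\mathfrak g(F)$. Suppose that $[\mathfrak d,\mathfrak d]\subset\mathfrak c$ and $(x,[\mathfrak d,\mathfrak c])=0$. Suppose that the form $(x,[\cdot,\cdot])$ vanishes on $\mathfrak x$ and on $\mathfrak y$, and puts them in duality. Then ([GRS], Lemma 7.1)
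$$(1)\qquad \varphi_{\mathfrak c+\mathfrak y,x}=\int_{\mathfrak y(\mathbb A)}(\exp(y)\varphi)_{\mathfrak c+\mathfrak x,x}\,\psi(-(x,y))\,dy .$$
The same integral over $F_v$ transforms $(\mathfrak c+\mathfrak x,x)$-equivariant maps on a smooth representation into $(\mathfrak c+\mathfrak y,x)$-equivariant ones. The action of $\mathfrak x$ multiplies the integrand by characters of $y$. Hence the integrand is a Schwartz function, locally uniformly in holomorphic families. The transformation is bijective by Fourier inversion. At almost all places it does not change the value on spherical vectors. We call it an *exchange*.

We shall use (1) as follows. Let $\deg_t=\deg+t\deg'$ be a family of gradings, and let $f$ satisfy $\deg f=-1$, $\deg' f=0$. Let $\mathfrak u_t$ be the part of $\mathfrak g$ where $\deg_t>\frac12$. Let $\mathfrak w^\pm$ be the part where $\deg_t=\frac12$ and $\pm\deg'>0$. On crossing $t$, the algebra $\mathfrak u_t\oplus\mathfrak w^-$ is replaced by $\mathfrak u_t\oplus\mathfrak w^+$. In our cases, the radical $\mathfrak x_0$ of $(f,[\cdot,\cdot])$ on $\mathfrak w^+\oplus\mathfrak w^-$ lies in $\mathfrak w^+$. It consists of the elements commuting with $f$.

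Expand the coefficient $(\mathfrak u_t+\mathfrak w^-,f)$ along $\mathfrak x_0$. By (1), the term of the trivial character is an exchange of the coefficient $(\mathfrak u_t+\mathfrak w^+,f)$. Any other term factors through a coefficient $(\mathfrak u_t+\mathfrak x_0,x)$, and every element of $x+(\mathfrak u_t+\mathfrak x_0)^\perp$ has the form

(2) $\quad\tilde x=f+y+(\text{terms with }\deg_t>-\frac12)$, where $\deg_ty=-\frac12$ and $(y,\mathfrak x_0)\neq0$.

### 2.2. Small spaces

For $x\in\mathfrak g$, put $Q_x(w)=\langle x^nw,x^{n+1}w\rangle$. This quadratic form has the same rank as $x^N$. Call $x$ *small* if $Q_x=0$ in the linear case, and if $Q_x$ is the square of a linear form in the metaplectic case.

A translation-stable space $\mathcal X$ of functions is *small* if there is a finite set $S$ of places with the following property: if a coefficient $(\mathfrak u,x)$ is non-zero on $\mathcal X$ and $u\notin S$, then $x+\mathfrak u^\perp(F_u)$ contains a small element $\tilde x$.

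**Lemma.** *(i) Let $\mathcal X$ be an irreducible automorphic representation. Suppose that, for almost all $u$, $\mathcal X_u$ is a subquotient of $\chi_1(\det)\times\dots\times\chi_n(\det)\rtimes\omega_0$, where $\omega_0$ is trivial in the linear case and is a Weil representation $\omega$ in the metaplectic case. Then $\mathcal X$ is small, and one can take $\tilde x^{N+1}=0$.*

*(ii) The descent of a small space is small.*

Proof. (i) Let $\mathfrak q$ be the inducing parabolic algebra. By localization on the flag variety ([BZ], §6), after conjugating $\mathfrak q$, the representation $\omega_0$ has non-zero $(\mathfrak u\cap\mathfrak q,x)$-coinvariants. In the linear case this says that $x$ is orthogonal to $\mathfrak u\cap\mathfrak q$; put $x_0=0$.

In the metaplectic case, $\mathfrak u\cap\mathfrak q$ preserves a Lagrangian $\Lambda$ of the symplectic space underlying $\omega_0$. Define the moment map $\mu$ by $\langle w,\mu(y)w\rangle=\langle y,w\rangle^2$. Localization in the Schrödinger model gives a $y$ such that $x$ and $\mu(y)$ agree on the stabilizer of $y+\Lambda$. As $y$ varies in its coset, $\mu(y)$ runs through all extensions of this linear form to $\mathfrak u\cap\mathfrak q$. So some $x_0=\mu(y)$ agrees with $x$ on $\mathfrak u\cap\mathfrak q$. In both cases:

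(1) there is $\tilde x\in x+\mathfrak u^\perp$ that is the sum of $x_0$ and an element of the nilradical of $\mathfrak q$.

This holds for any number of linear blocks. With $n$ blocks, $\tilde x^nw$ is orthogonal to the isotropic flag. So $Q_{\tilde x}(w)=\langle w',x_0w'\rangle$, where $w'$ is the image of $\tilde x^nw$ in the middle quotient. Since $x_0^2=0$, (i) follows.

(ii) Suppose that $(\mathfrak u',x')$ is non-zero on the descent from $C\oplus U$ to $U$. Choose a Lagrangian $\Lambda\subset U$ stable under $\mathfrak u'$. The $c_{1/2}\Lambda$-invariant form on $\nu$ is fixed by $\exp\mathfrak u'$. So the coefficient $(\mathfrak g_{\ge1}+c_{1/2}\Lambda+\mathfrak u',f_C+x')$ is non-zero on $\mathcal X$. Let $\tilde x$ be a corresponding small element. Conjugating by $\exp(c_{1/2}\Lambda)$ and then by $\exp\mathfrak g_{\ge1}$, we move it into the Slodowy slice:
$$\tilde x=f_C+x_1+cv+y .$$
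Here $x_1\in x'+\mathfrak u'^\perp\subset\mathfrak{sp}(U)$, $c$ is the top vector of $C$, $v\in U$, and $y\in\mathfrak{sp}(C)$ has positive degree.

For $w\in U$ and $1\le k\le\dim C$, we have $\tilde x^kw=x_1^kw+\langle v,w\rangle f_C^{k-1}c$ modulo higher vectors of $C$. In the linear case this gives $0=Q_{\tilde x}(w)=Q_{x_1}(w)-\langle v,w\rangle^2$. In the metaplectic case it gives $Q_{\tilde x}(w+\alpha c)=Q_{x_1}(w)+\alpha^2$, which forces $Q_{x_1}=0$. So $x_1$ is small. $\square$

### 2.3. Constant terms of a descent

**Lemma.** *Let $\mathcal X$ be as in Lemma 2.2(i), on the group of $C\oplus U_p$. The constant term of $D(\varphi,\Phi)$ along the parabolic subgroup with linear block $GL_p$ is an absolutely convergent integral of descents, from $C\oplus U$ to $U$, of the corresponding constant terms of translates of $\varphi$. The integral is a composite of exchanges and a pairing with $\Phi$. It commutes with the group of $U$, and it twists the normalized action of $GL_p$ by $|\det|^{1/2}$.*

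Exchanges are invertible. So one side vanishes identically if and only if the other does. This remains true after taking a Whittaker coefficient on $GL_p$ and projecting to a cuspidal representation of the group of $U$.

Proof. Write $U_p=Z\oplus U\oplus Z^*$, and give $Z,Z^*$ the degrees $t,-t$. For small $t>0$ we have $\mathfrak u_t=\mathfrak g_{\ge1}+c_{1/2}Z$. The $c_{1/2}Z$-invariant map from the Weil representation of $U_p$ to that of $U$ is fixed by the unipotent radical $\exp(Z^2+ZU)$. Unfolding the theta series along $c_{1/2}Z^*$ therefore expresses the constant term by the coefficient $(\mathfrak u_t+Z^2+ZU,f_C)$.

Let $t$ increase, and put $m=\dim C$. At $t=\frac14$ and $t=\frac12$, the radicals $\mathfrak x_0$ are $Z^2$ and $ZU$, on which the trivial character is already imposed. At $t=j+\frac12<\frac m2$, we exchange $Z^*c_{j+1}$ with $Zc_{-j}$.

At $t=\frac m2$, the radical is $Zc_{(1-m)/2}$. For $\tilde x$ as in 2.1(2), there is $w\in Z$ such that $\tilde xw$ has leading term $\alpha c_{(m-1)/2}$ with $\alpha\ne0$. Then $\langle\tilde x^{m/2}w,\tilde x^{m/2+1}w\rangle=\gamma\alpha^2$, so $\tilde x^{m+1}\neq0$. Lemma 2.2(i) excludes this. So only the trivial character contributes.

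For larger $t$ we have the descent of the constant term. The twist is by $|\det|^{m/2}$ from the modulus characters, by $|\det|^{1-m/2}$ from the exchanges, and by $|\det|^{-1/2}$ from the Weil representation. The last also supplies or removes $\chi_\psi$. $\square$

### 2.4. The coefficient $\lambda$

Write $U_N=L\oplus U\oplus L'$, with $L,L'$ isotropic. Choose bases $(e_j)$, $-n<j<n+1$, of $L$ and $(e'_j)$, $-n-1<j<n$, of $L'$, where $j\in\frac12+\mathbb Z$, such that $\langle e_i,e'_j\rangle=\frac12\delta_{i,-j}(-1)^{i-1/2}$. Let $f$ lower all indices by one. Put
$$\deg_te_j=j+t,\qquad \deg_te'_j=j-t,\qquad \deg_tU=0 .$$
For large $t$, the coefficient $(\mathfrak u_t,f)$ is the constant term along the stabilizer of $L$, followed by the Whittaker coefficient on $GL(L)=GL_N$. We call it $\lambda(\varphi)$ and regard it as a function on the group of $U$.

The grading $t=-\frac12$ comes from an $\mathfrak{sl}_2$-triple containing $f$. The centralizer of this triple contains an $SL_2$, with nilpotent element $\iota:e'_j\mapsto e_{j+1}$. For $t>-\frac12$, the radicals $\mathfrak x_0$ lie in $\mathfrak w^+$. They are $F\iota f^k$ at $t=\frac k2-\frac14$, for $k<N$ even, and $e_{1/2-n}U$ at $t=n$.

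**Lemma.** *On a small space, the coefficient $(\mathfrak u_t,f)$ for generic $t>-\frac14$ is obtained from $\lambda$ by exchanges.*

Proof. We show that $\tilde x^N$ has rank at least $2$ whenever $\tilde x$ is as in 2.1(2) and $t>-\frac14$. Since $f^N=0$, the component of $\tilde x^N$ of lowest degree is $A=\sum_if^iyf^{N-1-i}$. By semicontinuity, it suffices to bound the rank of $A$. Now $A$ vanishes when $y\in[f,\mathfrak g]$, so it depends only on the restriction of $y$ to $\mathfrak x_0$.

If $\mathfrak x_0=F\iota f^k$ with $k\ge2$, we may assume that $y$ maps $L$ to $L'$ and kills $U+L'$. The derivative of the Cayley–Hamilton identity on $L$ gives $\iota A=\mathrm{tr}(\iota yf^k)f^{N-1-k}$, which has rank $k+1$.

If $\mathfrak x_0=e_{1/2-n}U$, then $A$ sends $e_{n+1/2}$ to a non-zero vector of $U$. Since $A\in\mathfrak g$, it also sends some vector of $U$ to $e'_{-n-1/2}$. $\square$

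### 2.5. Unary theta series

**Lemma.** *Let $\xi$ be a genuine function on $[Mp_2]$ whose constant term transforms by a character of the torus. Suppose that the Fourier coefficients of all its translates, relative to some additive character, are supported on the squares of $F$. Then $\xi$ is the sum of a theta series in $\otimes_v\omega_v^+$ and of theta series whose central characters are different from that of $\otimes_v\omega_v^+$. Here $\omega_v^+$ is the even Weil representation for that additive character.*

Proof. At each finite place, the module generated by $\xi$ has no Whittaker model for a non-square. Suppose that the constant term is non-zero. It generates a submodule of a principal series with this property. So that principal series is the one with socle $\otimes\omega_v^+$. Its exponent is negative, so $\xi$ is square-integrable.

The part of $\xi$ orthogonal to cusp forms generates a unitary submodule of this principal series. It is therefore an even theta series. The cuspidal constituents have Whittaker models for one square class only. By [W2] they are unary theta representations that are odd at some place. $\square$

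### 2.6. Two successive descents

Let $f'$ send $e_{n+1/2}$ to $e'_{n-1/2}$ and $e_{1/2-n}$ to $e'_{-n-1/2}$, and kill $U$ and the other basis vectors. Under $x=f+f'$, the space $L\oplus L'$ is the sum of two chains:
$$b_{n+1/2}=e_{n+1/2},\quad b_j=e_j+e'_j,\quad b_{-n-1/2}=2e'_{-n-1/2};\qquad a_j=e_j-e_j'\qquad(|j|<n).$$
The chain $b$ has length $N+1$ and sign $1$. The chain $a$ has length $N-1$ and sign $-1$. Let $DD(\varphi,\Phi,\Phi')$ be the composite descent from $U_N$ to $U$. It removes $a$ first in the linear case, and $b$ first in the metaplectic case. Let $\mathbf z$ be the rational element $-1$ of the intermediate group. It acts on $\varphi\otimes\bar\Phi$.

Let $\mathcal X$ be a small space. Let $p$ be a continuous equivariant map from functions on the group of $U$ to a smooth representation $\mathcal V$, with $p\lambda\ne0$ on $\mathcal X$. In the metaplectic case, assume that $\mathcal X$ and $\mathcal V$ have central characters, and that the centre of $GL_N$ acts on $p\lambda$ by a character.

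**Proposition.** *There is an operation $T=\otimes T_v$ on maps having the equivariance of $\lambda$. It commutes with equivariant maps of the source and of the target, preserves holomorphic dependence on parameters, and satisfies the following.*

*(i) In the metaplectic case, $pDD=T(p\lambda)\ne0$.*

*(ii) In the linear case, $pDD=T(p\lambda)+T(p\lambda)\circ\mathbf z$. If $\lambda_v\neq0$, then $T_v(\lambda_v)$ and $T_v(\lambda_v)\circ\mathbf z$ are linearly independent.*

Proof. Call the first chain $(c_i)$ and the second $(d_j)$. For a set $\Sigma$ of pairs $(i,j)$, let $\mathfrak r_\Sigma$ be spanned by
$$c_ic_{i'}\ (i+i'\ge1),\quad d_jd_{j'}\ (j+j'\ge1),\quad c_iU\ (i>1),\quad d_jU\ (j>1),\quad c_id_j\ ((i,j)\in\Sigma).$$
Suppose that $\Sigma$ is stable under increasing $i$ or $j$, contains the pairs with $i,j>0$, and satisfies

(1) $\quad(i,j),(i',-j)\in\Sigma\Rightarrow i+i'\ge2$, and $(i,j),(-i,j')\in\Sigma\Rightarrow j+j'\ge2$.

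Then $\mathfrak r_\Sigma$ is a subalgebra on which $x$ defines a character. It is unipotent, because the torus of the bigrading has no fixed vector in it. It is normalized, with its character, by $c_{1/2}U+d_{1/2}U$.

Start with $\Sigma=\{i>1\}\cup\{(\frac12,j):j>0\}$. The representation $\nu\otimes\nu'$ of the product of the two unipotent groups is induced from the Heisenberg representation of $\mathfrak r_\Sigma+c_{1/2}U+d_{1/2}U$. The latter has the $Sp(U)$-stable Lagrangians $e_{1/2}U$ and $e'_{1/2}U$. Unfolding $\theta_\Phi\theta_{\Phi'}$ expresses $DD$ as the integral, against $\overline{\Phi\otimes\Phi'}$, of the coefficient attached to $x$ and to the sum of $\mathfrak r_\Sigma$ and either Lagrangian.

Now take $i=\frac32,\frac52,\dots$ in increasing order. For each $i$, take $j\ge i$ in decreasing order, and replace $(i,-j)$ by $(1-i,j)$. The set stays stable under increasing the indices. The first condition of (1) persists because $(i,-j)$ has just been removed. The second persists because column $i-1$ has already been cut down to $j'\ge2-i$. The bracket $[c_id_{-j},c_{1-i}d_j]$ is a non-zero multiple of $c_ic_{1-i}$, on which $x$ is non-zero. So each step is an exchange.

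We end with $\mathfrak g_{\ge1}$, for the grading $t=0$, in the metaplectic case. In the linear case, one root vector $a_{1/2-n}b_{n+1/2}$ of $\mathfrak g_{\geq1}$ is missing.

*The linear case.* Expand along the missing root. The terms are the coefficients $(\mathfrak g_{\ge1},x_\alpha)$, $\alpha\in F$, where $x_\alpha b_{n+1/2}=b_{n-1/2}+\alpha a_{n-1/2}$. If $\tilde x\in x_\alpha+\mathfrak g_{\ge1}^\perp$, then $Q_{\tilde x}(b_{n+1/2})=1-\alpha^2$. So only $\alpha=\pm1$ contribute, and $\mathbf z$ interchanges these two terms.

The element $x_1$ is conjugate to $f$ by a diagonal element. Use the Lagrangian $e_{1/2}U$ for this term. It is then the coefficient $(\mathfrak u_t,f)$ for small $t>0$, to which Lemma 2.4 applies. The resulting composite of integrals is $T$. Locally, undoing the exchanges made above turns $T_v(\lambda_v)$ and $T_v(\lambda_v)\circ\mathbf z$ into non-zero maps with distinct characters on the missing root. This proves (ii).

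*The metaplectic case.* Use the Lagrangian $e'_{1/2}U$. We obtain the coefficient $(\mathfrak u_t,f+f')$ for $-\frac14<t<0$. Since $N$ is odd, the covering is non-trivial over the $SL_2$ of 2.4. So
$$\xi(g)=p\big((g\varphi)_{\mathfrak u_{-1/2},f}\big)$$
is a genuine $\mathcal V$-valued function on $[Mp_2]$. By the crossing at $t=-\frac14$, its $\alpha$-th Fourier coefficient is an exchange of the coefficient $(\mathfrak u_t,f+\alpha f')$. A corresponding $\tilde x$ has $Q_{\tilde x}(e_{n+1/2})=\alpha$. So this coefficient vanishes unless $\alpha$ is a square at almost all places, hence in $F$.

By Lemma 2.4, the constant term $\xi_0$ is obtained from $p\lambda$ by exchanges. In particular it is not always zero. Apply Lemma 2.5 to the scalar components of $\xi$. They all have the same central character, since $-1_{L+L'}=(-1_{U_N})(-1_U)$. So they are all even theta series.

The first coefficient of an even theta series is obtained from its constant term by a Whittaker functional on $\otimes\omega_v^+$. This functional is the product of suitably normalized Jacquet integrals, each defined on the whole local principal series. We define $T$ by inserting them between the exchanges. This proves (i). $\square$

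In the linear case, let $\varepsilon=\otimes\varepsilon_v$ be an automorphic central character of the intermediate group. By (ii), the $\varepsilon$-component of $pDD$ is $2\otimes_vT_v^{\varepsilon_v}$, and every factor is non-zero.

## 3. Residual representations

From now on $\rho$ is fixed and tempered, and $\tau$ is a generic parameter for $G$.

### 3.1. Three residues

Consider the Eisenstein series $E(\phi,s)$, with one variable for each cuspidal constituent, near the points

(a) $\sigma[\frac12]\rtimes\pi$ on $G_a$;

(b) $\sigma[1]\times\tau[\frac12]\rtimes\rho$ on $H_N$;

(c) $\sigma[\frac32]\times\tau[1]\times\sigma[\frac12]\rtimes\pi$ on $G_{a+N}$.

In (a) and (c), $\pi$ is cuspidal with parameter $\tau$. In (c) we assume $L(\frac12,\tau\times\sigma)\ne0$. Since $\sigma$ is tempered, 1.3(2) shows that all the local induced representations are standard modules. It also shows that the local factors $L(\frac12,\tau_v\times\sigma_v)$ are finite.

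The cuspidal constant terms are sums of operators $M(w,s)$, each a product of operators of rank one. Those with argument $0$ are holomorphic and invertible. Each of the others is the product of absolutely convergent local integrals, at the places of a finite set $S$, and of a ratio
$$\frac{L^S(x,\mu\times\mu')}{L^S(x+1,\mu\times\mu')}\qquad\text{or}\qquad\frac{L^S(x,\mu\times\kappa)\,L^S(2x,\mu,r)}{L^S(x+1,\mu\times\kappa)\,L^S(2x+1,\mu,r)} .$$
Here $x$ is near $\frac12,1,\frac32,\dots$, and $(\kappa,r)$ is $(\tau,r_G)$ or $(\sigma,r_H)$. The only zeros come from the values $L(\frac12,\tau_i\times\sigma_j)$. The only poles are simple, and lie along the following independent hyperplanes:

- in (a), $\sigma_j$ has exponent $\frac12$;
- in (b), $\sigma_j$ has exponent $1$, or $\tau_i$ has exponent $\frac12$;
- in (c), the two exponents of $\sigma_j$ differ by $1$, or the second is $\frac12$, or $\tau_i$ has exponent $1$.

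Take the residue along all these hyperplanes. In (b), take the residues for the $\sigma_j$ first, and then divide by $\prod_iL(s_i,\tau_i\times\sigma)$, where $s_i$ is the exponent of $\tau_i$. This division creates no pole. Indeed, every remaining $w$ changes the signs of all the $\sigma_j$. So $M(w,s)$ contains the factor $L^S(s_i,\tau_i\times\sigma)$ if $w$ changes the sign of $\tau_i$, and the factor $L^S(1-s_i,\tau_i\times\sigma)$ otherwise.

Call the three spaces of residues $\mathcal E(\pi)$, $X$ and $Y$. Only those $w$ which make every exponent negative survive, so the residues are square-integrable. The term of the longest $w$ shows that $X\ne0$ and $Y\ne0$. It shows that $\mathcal E(\pi)\neq0$ if and only if $L(\frac12,\tau\times\sigma)\ne0$. A non-zero unitary quotient of a standard module is its Langlands quotient. So these representations are irreducible, and their local components are the Langlands quotients.

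### 3.2. Their coefficient $\lambda$

Put $\varpi=\sigma[1]\times\tau[\frac12]$. Its local components are irreducible and generic, because their exponents differ by less than $1$. The intertwining operator $\varpi_v\rtimes\rho_v\to\varpi_v^\vee\rtimes\rho_v$ has image $X_v$, which is the socle of its target. Let $\lambda_v$ be the composite of this operator, evaluation at $1$, and the Whittaker functional of $\varpi_v^\vee$.

**Lemma.** *The representations $X$ and $Y$ satisfy the hypothesis of Lemma 2.2(i). On $X$, $\lambda$ is a non-zero multiple of $\otimes\lambda_v$. On $Y$, $\lambda$ is non-zero and takes values in $\mathcal E(\pi)$, and $GL_N$ acts through the Whittaker model of $\varpi^\vee[-\frac12]$.*

Proof. At an unramified place $u$, the parameters $\sigma_u$ and $\tau_u$ together consist of $n$ pairs $\chi^{\pm1}$ and one trivial character. For $X$, a pair gives a block $\chi(\det_3)$ or $\chi(\det_2)$. For $Y$, it gives $\chi(\det_4)$ or $\chi(\det_3)$. The trivial character gives the trivial representation of $Sp_2$, or the even Weil representation of $Mp_2$ or $Mp_4$. Comparing Satake parameters proves the first assertion.

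Apply the geometric lemma to this induced representation. To a generic constituent on $GL_N$, each linear block can contribute at most one character from each end, and $\omega_0$ at most one character. As $N=2n+1$, all of them must do so. So only one central exponent of $GL_N$ occurs in $\lambda$.

In the constant term, consider the term of the shortest $w$ that changes the signs of the first $N$ coordinates. Its central exponent is strictly smaller than that of any other term. Its residue is non-zero, because the residue for the longest element factors through it. Its $GL_N$-part is an Eisenstein series for $\tau[-\frac12]\times\sigma[-1]$, twisted by $[-\frac12]$ in the case of $Y$. This series is holomorphic and has a non-zero Whittaker coefficient. Its other part lies in $\rho$ for $X$ and in $\mathcal E(\pi)$ for $Y$. So this term alone gives $\lambda$. $\square$

### 3.3. Periods of Eisenstein series

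**Lemma.** *Let $\pi$ be cuspidal on $G$, and let $E(\phi,s)$ be induced from $\times_j\sigma_j[s_j]\rtimes\pi$.*

*(i) If $B_\rho=0$ on $\pi$, then $B_\rho(E(\phi,s),\Phi)=0$.*

*(ii) If $\pi$ has generic parameter $\tau$ and $B_\rho\ne0$ on $\pi$, then $B_\rho\ne0$ on $\mathcal E(\pi)$. In particular $L(\frac12,\tau\times\sigma)\neq0$.*

Proof. Write $V_a=C\oplus W$. Write $E$ as a sum over isotropic subspaces $L$ of dimension $a$, with inducing datum the Eisenstein series $\mu=\times_j\sigma_j[s_j]$ on $GL_a$. Each $R(F)$-orbit contains a graded $L$. Its term is invariant under $\exp(L\cdot L^\perp)$, so it contributes zero unless $f_CL\subset L$. In that case $L$ is the sum of a subspace $Z\subset W$ and the span of the last $a-\dim Z$ vectors of $C$.

Suppose that $Z\ne0$. Then $L\cdot L^\perp$ contains $c_{1/2}Z$ and the nilradical of the stabilizer of $Z$ in $H$. Integration over $[c_{1/2}Z]$ makes the theta series invariant under that nilradical. So the term vanishes, because $\rho$ is cuspidal.

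One orbit remains. Let $N^+\subset\exp\mathfrak n$ be the unipotent radical opposite to its stabilizer. For $\mathrm{Re}\,s$ sufficiently dominant we get
$$(1)\qquad B_\rho(E(\phi,s),\Phi)=\int_{N^+(\mathbb A)}(\mathrm{Wh}\otimes B_\rho)\big(\phi_s(n),\nu(n)\Phi\big)\,dn,$$
where Wh is the Whittaker coefficient on $GL_a$. This proves (i).

By 1.3(3), the integral (1) is Eulerian. At an unramified place, normalize both functionals to be $1$ on spherical vectors. We claim that the local integral $Z(x)$ for $\mu_u[x]$ is
$$(2)\qquad \frac{L(x+\frac12,\mu_u\times\sigma_u)}{L(x+1,\mu_u\times\tau_u)\,L(2x+1,\mu_u,r_G)} .$$
Split $N^+(F_u)$ according to the value of $|\det|$ in the Iwasawa decomposition. This gives $Z(x)=\sum_{k\ge0}\alpha_kq^{-kx}$, with $\alpha_0=1$, and each $\alpha_k$ is a finite sum.

First let $\mu_u,\pi_u$ be tempered and $x$ imaginary. We compute $\mathcal L_{\mu_u[x]\rtimes\pi_u,\rho_u}$ as in the first case of the proof of [W1], Proposition 5.2. Write the inner product as an integral over $N^+$. This introduces the constant $\Delta_{G_a}\Delta_G^{-1}\Delta_{GL_a}^{-1}$, where $\Delta_{GL_a}=\prod_{i\le a}\zeta_u(i)$. The truncated integral remains absolutely convergent, since the same Harish-Chandra function $\Xi$ bounds the integral of absolute values. It becomes an integral over $N^+\times N^+$ of the product of two forms: $\mathcal L_{\pi_u,\rho_u}$, and the Whittaker integral of coefficients of $\mu_u$. The pieces of $N^+$ are stable under the compact torus, so the truncation can be removed on each pair of pieces. Both forms have rank one. On spherical vectors the second equals $\Delta_{GL_a}L(1,\mu_u\times\mu_u^\vee)^{-1}$ [LM1]. It follows that $\sum|\alpha_k|<\infty$ and that, on spherical vectors,
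$$\mathcal L_{\mu_u[x]\rtimes\pi_u,\rho_u}=\frac{\Delta_{G_a}}{\Delta_G\,L(1,\mu_u\times\mu_u^\vee)}\,|Z(x)|^2\,\mathcal L_{\pi_u,\rho_u}.$$
By 1.3(4), the quotient of $Z(x)$ by (2) has modulus $1$ on the circle $|q^{-x}|=1$. It is holomorphic inside the circle, continuous up to it, and equal to $1$ at the centre. So it is identically $1$.

The $\alpha_k$ are polynomial in the Satake parameter of $\mu_u$. By Bernstein's continuation principle they are rational in that of $\pi_u$. They are regular at our $\pi_u$. Indeed, along a curve through this point, the leading term of the normalized functional is a non-zero functional on the principal series. By 1.3(2) and (3) it is a multiple of the local component of $B_\rho$, which is non-zero on spherical vectors. This proves (2) in general.

At $v\in S$, take sections with small support in the open cell. Then (1) is $\prod_jL^S(s_j+\frac12,\sigma_j\times\sigma)$ times a function that is holomorphic and non-zero at $s_j=\frac12$. Its residue is non-zero, which proves (ii). $\square$

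### 3.4. The descent of $X$ is discrete

**Lemma.** *The descent $DX$ is contained in the discrete spectrum of $G_a$.*

Proof. The cuspidal exponents of $X$ are the $\sigma_j[-1]$ and $\tau_i[-\frac12]$, in some order. By Lemma 2.3, the constant terms of $DX$ are finite under the centre of $GL_p$ and under the centre of its enveloping algebra. Their exponents are made of the $\sigma_j[-\frac12]$ and $\tau_i[0]$. So they are negative, unless the $GL_p$-part involves only the $\tau_i$.

We show that such a component is zero. The other part of the constant term of $X$ is then square-integrable, with parameter $(\sigma,3)\boxplus(\tau',2)$, where $\tau'$ is a proper summand of $\tau$. Choose an unramified place where all the $\tau_i$ have trivial central character. There it has a description as in 3.2, with at most $n-1$ linear blocks, or with $n$ blocks and no middle factor. The second possibility occurs only in the metaplectic case. By 2.2(1), we get $\tilde x^{N-2}=0$ in the linear case and $\tilde x^{N-1}=0$ in the metaplectic case. But a non-zero descent along a chain of length $m$ requires $\tilde x^{m-1}\ne0$. So the component vanishes.

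Thus all exponents are negative. On a Siegel set, a function of uniform moderate growth differs from its constant term along a maximal parabolic subgroup by a function that decreases rapidly in the corresponding simple root ([MW], I.2.10). Applying this to each simple root in turn gives $DX\subset L^2$.

Project a function of $DX$ to the part of $L^2$ attached to one cuspidal datum. Its cuspidal components are then finite under the centre of the enveloping algebra, and hence so is the projection itself. So the projection lies in the discrete spectrum. $\square$

## 4. The local components of the descent

### 4.1. Weak containment

In this subsection everything is over a local field.

**Lemma.** *Let $\pi,\rho$ be irreducible and tempered, with $m(\pi,\rho)=1$. Then $\pi$ is weakly contained in the unitary induced representation $\mathrm{Ind}_R^G(\nu\otimes\rho)$.*

Proof. Let $2r=\dim V-\dim W$. Choose a unitary principal series $\mu$ of $GL_r$ such that $\mu\rtimes\rho$ is irreducible. Let $\nu_V$ be the Weil representation of $V$ with the sign of $\nu$. In the mixed model, its restriction to the parabolic subgroup is induced from the subgroup in which $GL_r$ is replaced by the mirabolic subgroup. On the mirabolic subgroup, $\mu$ is induced from a generic unipotent character. Hence
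$$\nu_V\otimes(\mu\rtimes\rho)\simeq\mathrm{Ind}_R^G(\nu\otimes\rho).$$
By 1.3(3), we may therefore assume $V=W$, of dimension $2k$.

The smooth coefficients of $\nu\otimes\rho$ are Harish-Chandra Schwartz functions, with Fourier transform $\mathcal L_{\pi,\rho}$ at $\pi$. By the Plancherel formula, it suffices to show that $\mathcal L_{\pi,\rho}\neq0$. By the uniqueness in 1.3(3), it suffices to find one pair in the packet with $\mathcal L\ne0$.

We use orthogonal spaces $Y_+=Y_-\oplus\langle\pm1\rangle$ with $\dim Y_-=2k+\delta$. Take $\delta=1$ at finite places and $\delta=0$ at archimedean places. At an archimedean place, the orthogonal parameter contains a quadratic character. In both cases, with suitable discriminants and sign, our two packets correspond by theta lifting to tempered packets for $O(Y_+)$ and $O(Y_-)$ ([GS], [AG], [AB], [P]).

By the local Gross–Prasad conjecture and [W1], Proposition 5.7 (see [Lu] for archimedean fields), some relevant pair $(B_+,B_-)$ in these packets has a non-zero integral of coefficients over $O(Y_-)$. After twisting both by $\det$ if necessary, $B_+$ is the lift of a representation $\pi_+$ in one of our packets. The coefficients of $B_+$ are given by the integrals of those of $\omega_{Y_+}\otimes\bar\pi_+$ over the group of $V$. This is the non-vanishing of the doubling integral ([GQT], §11). At archimedean places it holds because the ranks are equal, so that $\pi_+$ lifts to a unique $Y_+$ of the given discriminant.

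We thus have a non-zero double integral of coefficients of $\omega_{Y_+}\otimes\bar\pi_+\otimes\bar B_-$. It converges absolutely. Indeed, in logarithmic Cartan coordinates $\alpha_i,\beta_j\geq0$, the coefficients of $\omega_{Y_+}$ are bounded by a multiple of
$$\exp\Big(-\sum_{i,j}\max(\alpha_i,\beta_j)-\tfrac12(\dim Y_+-2l)\sum_i\alpha_i\Big),$$
where $l$ is the Witt index of $Y_-$. Up to a polynomial factor, the rest of the integrand contributes the two half-sums of positive roots. The total exponent is piecewise linear. On the extremal ray where $p$ of the $\alpha_i$ and $q$ of the $\beta_j$ equal $1$ and the others vanish, it is $-\frac12\big((p-q)^2+\delta p+(1-\delta)q\big)<0$.

Now write $\omega_{Y_+}=\omega_{Y_-}\otimes\omega^{\pm1}$ and integrate first over $O(Y_-)$. This gives a coefficient of the theta lift of $B_-$ [Li]. The remaining integral is $\mathcal L$ for a pair in our packet. $\square$

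### 4.2. Globalization

Fix a place $v$, and a family $\pi(z)$ as in 1.3(2) with $m(\pi(z),\rho_v)\neq0$. Call $z\in\Omega$ *good* if there is a cuspidal representation $\tilde\pi$ with generic parameter such that $B_\rho\ne0$ on $\tilde\pi$ and $\tilde\pi_v\subset\pi(z)$.

**Lemma.** *The closure of the set of good points contains every imaginary $z$.*

Proof. It suffices to treat generic imaginary $z$, for which $\pi_v=\pi(z)$ is irreducible. Choose two more places $u_1,u_2$, odd and unramified. Let $\pi_{u_1}$ be an irreducible unramified tempered principal series. By 1.3(4), $m(\pi_{u_1},\rho_{u_1})=1$.

At $u_2$ there is a supercuspidal $\pi_{u_2}$ with $m(\pi_{u_2},\rho_{u_2})=1$. If $H$ is metaplectic, the packet of $\rho_{u_2}$ is a singleton, so any supercuspidal packet contains one. If $H$ is linear, take as parameter a sum of distinct irreducible symplectic representations induced from the unramified quadratic extension. It is stable under the unramified quadratic twist. So 1.3(3) selects the same member for $H$ as it does for an unramified parameter, namely $\rho_{u_2}$.

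Put $S=\{v,u_1,u_2\}$, and let $w$ be another finite place. Let $\phi$ lie in the compact induction of $\nu\otimes\rho$, and in the Bernstein component of $\pi_{u_2}$ at $u_2$. Regard it as a function on $R(F)\backslash G(\mathbb A)$, and put
$$P_\phi(x)=\sum_{\gamma\in R(F)\backslash G(F)}\phi(\gamma x).$$
This sum is locally finite and of moderate growth. It is cuspidal, and orthogonal to the cuspidal representations on which $B_\rho$ vanishes.

Suppose that $V\neq W$. For $g\in G(F_S)$, we have $\langle gP_\phi,P_\phi\rangle=\int P_\phi(xg)\overline{\phi(x)}\,dx$, the integral being over $R(F)\backslash G(\mathbb A)$. Shrink the support of $\phi_w$ to $R(F_w)$, keeping its norm fixed. At each point of $[R]$, only $\gamma=1$ eventually contributes. Since $\rho$ is rapidly decreasing, dominated convergence gives the limit $\langle g\phi,\phi\rangle$, uniformly for $g$ in compact sets.

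Suppose that $V=W$. Then $P_\phi$ is a sum of products $\theta_\Phi\varphi'$. Average $\langle gP_\phi,P_\phi\rangle$ over the translates of $\Phi_w$ by a growing lattice in the Heisenberg group. These lattices equidistribute in $[V]$, so the limit is again $\langle g\phi,\phi\rangle$.

In both cases, Lemma 4.1 shows that $\otimes_{u\in S}\pi_u$ is weakly contained in the span of the $P_\phi$. So it is a limit, in the Fell topology, of components of cuspidal representations $\tilde\pi$ with $B_\rho\ne0$. Their Satake parameters at $u_1$ approach the unit circle, so their Arthur parameters are eventually generic.

After passing to a subsequence, the $\tilde\pi_v$ lie in one family of type 1.3(2). By the uniform bound on exponents, their parameters converge inside the domain of that family. The representation $\pi(z)$ is a constituent of the limit. By 1.3(2), the limiting inducing datum is conjugate to that of $\pi(z)$. $\square$

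### 4.3. The case of a non-zero period

Keep $v$ and the family $\pi(z)$. The maps $\lambda_v$ of 3.2, formed with $\tau(z)$, depend holomorphically on $z\in\Omega$. The central character of $\varpi_v$ does not depend on $z$. Nor does the central character $\varepsilon_v$ of $\sigma_v[\frac12]\rtimes\pi(z)$. Put
$$\mathcal T(z)=T_v(\lambda_v)^{\varepsilon_v}\ \text{ if $H$ is linear},\qquad \mathcal T(z)=T_v(\lambda_v)\ \text{ if $H$ is metaplectic}.$$
This is a holomorphic family of maps $(\varpi_v\rtimes\rho_v)\otimes\bar\nu\otimes\bar\nu'\to\rho_v$. The Hecke algebra $\mathcal H=C_c^\infty(G_a(F_v))$ acts on the first two factors. Put $J_z=J(\sigma_v[\frac12]\rtimes\pi(z))$.

**Lemma.** *If $z$ is good and $h\in\mathcal H$ annihilates $J_z$, then $\mathcal T(z)\circ h=0$.*

Proof. Let $\tilde\pi$ be as in 4.2. By Lemma 3.3 we can form $\mathcal E(\tilde\pi)$, $X$ and $Y$ for its parameter, and $B_\rho\neq0$ on $\mathcal E(\tilde\pi)$. Let $\varepsilon$ be the central character of $\mathcal E(\tilde\pi)$. When $H$ is linear, we replace all functions on $[G_a]$ below by their $\varepsilon$-components.

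Apply Proposition 2.6 to $Y$. By Lemma 3.2, the functions of $DDY$ lie in the closure of $\mathcal E(\tilde\pi)$. Hence

(1) $h$ annihilates the descent of $\mathcal X=DY$.

The space $\mathcal X$ is small, by Lemma 2.2(ii). Let $p$ be the projection to $\rho$. By Lemmas 2.3 and 3.2, and since $B_\rho\ne0$ on $\mathcal E(\tilde\pi)$, the map $p\lambda$ is non-zero on $\mathcal X$. Moreover $GL_N$ acts on it through the Whittaker model of $\varpi^\vee$. So it defines a non-zero equivariant map
$$\mathcal X\longrightarrow\otimes_u(\varpi_u^\vee\rtimes\rho_u).$$
We may replace $\mathcal X$ by its component with the central character of the target. The image contains the $K$-finite vectors of the socle $\otimes X_u$.

Apply Proposition 2.6 to $\mathcal X$ and $p$. It shows that $pDD$ factors through the map just defined. On $\otimes X_u$ it is the same product of non-zero local maps as for $X$ itself, and the factor at $v$ is $\mathcal T(z)$. By (1), this product composed with $h$ vanishes. Hence $\mathcal T(z)\circ h=0$. $\square$

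### 4.4. Analytic continuation

Let $e$ be the idempotent attached to a finite set of types of a maximal compact subgroup of $G_a(F_v)$.

**Proposition.** *Let $z_0\in\Omega$, and let $h\in e\mathcal He$ annihilate $J_{z_0}$. There is $d\ge1$ such that $\mathcal T(z_0)\circ g\,h^d=0$ for all $g\in G_a(F_v)$.*

Proof. For $z\in\Omega$, the representations $\sigma_v[\pm\frac12]\times\delta_i[z_i]$ are irreducible. Factoring the intertwining operator therefore gives
$$J_z\simeq\delta_1[z_1]\times\dots\times\delta_k[z_k]\rtimes J(\sigma_v[\tfrac12]\rtimes\pi_0).$$
So $eJ_z$ has constant finite dimension, and the characteristic polynomial $P_z$ of $h$ on it is holomorphic in $z$. The element $gP_z(h)h$ annihilates $J_z$. By Lemma 4.3, $\mathcal T(z)\circ gP_z(h)h$ vanishes at the good points. By Lemma 4.2 it vanishes for imaginary $z$, hence on all of $\Omega$. Finally, $P_{z_0}$ is a monomial. $\square$

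## 5. Proof of the theorems

### 5.1. Construction of $\Pi$; proof of Theorem 2

Form $X$ from $\rho$ and $\tau$. For almost all $v$, the unramified representation $\pi_v$ with parameter $\tau_v$ satisfies $m(\pi_v,\rho_v)=1$, by 1.3(3) and (4). If $H$ is linear, choose an automorphic central character $\varepsilon$ of $G_a$, and let $\mathcal D$ be the $\varepsilon$-component of $DX$. If $H$ is metaplectic, let $\mathcal D=DX$.

By Proposition 2.6 and Lemma 3.2, $B_\rho$ is non-zero on $\mathcal D$, and it is given by a product of local maps. By Lemma 3.4, the closure of $\mathcal D$ in $L^2$ is a Hilbert sum of irreducible representations. After composition with a test function, $B_\rho$ is continuous for the $L^2$-norm. So $B_\rho\neq0$ on some irreducible summand $\Pi$.

**Proposition.** *Let $\pi_v$ have parameter $\tau_v$ and satisfy $m(\pi_v,\rho_v)=1$. If $H$ is linear, suppose that $\sigma_v[\frac12]\rtimes\pi_v$ has central character $\varepsilon_v$. Then $\Pi_v\simeq J(\sigma_v[\frac12]\rtimes\pi'_v)$ for some $\pi'_v$ with parameter $\tau_v$.*

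Proof. Write $\pi_v\subset\pi(z_0)$. The representation $J_{z_0}$ is a direct sum of representations of the stated form. Suppose that $\Pi_v$ is not one of them. By the density theorem, there are $e$ and $h\in e\mathcal He$ such that $h$ annihilates $J_{z_0}$ and is the identity on $e\Pi_v\neq0$.

By Proposition 4.4, $B_\rho\circ gh^d$ vanishes on $\mathcal D$ for every $g\in G_a(\mathbb A)$. By continuity it vanishes on $\Pi$. Since $e\Pi$ generates $\Pi$, this contradicts $B_\rho\neq0$. $\square$

The hypotheses hold at almost all places. So $\Pi$ has parameter $(\tau,1)\boxplus(\sigma,2)$, which proves Theorem 2.

### 5.2. The representation $\Pi$ is residual

Now let $\pi$ be as in Theorem 1. Assume that $m(\pi_v,\rho_v)=1$ for all $v$ and that $L(\frac12,\tau\times\sigma)\neq0$. Take for $\varepsilon$ the central character of $\sigma[\frac12]\rtimes\pi$. Then Proposition 5.1 applies at every place.

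By 1.3(1) and the uniqueness of isobaric decompositions, $\Pi$ is a subquotient of $\times_{j\in I}\sigma_j[-\frac12]\rtimes\Pi_0$, where $I$ is a set of indices and $\Pi_0$ is cuspidal.

**Lemma.** *The set $I$ contains every index.*

Proof. Suppose that $\mu=\sigma_j$ with $j\notin I$. Consider the global intertwining operator
$$M(s):\mu[s]\rtimes\Pi\to\mu[-s]\rtimes\Pi .$$
It is a subquotient of a product of cuspidal operators of rank one. Those for $\mu\times\sigma_i$, $i\in I$, have argument $0$ or $1$ at $s=\frac12$. They are holomorphic there, since $\mu\not\simeq\sigma_i$. The one for $\mu\rtimes\Pi_0$ has at most a simple pole ([MW], IV.3.11). So $M(s)$ has at most a simple pole at $s=\frac12$.

On the other hand, on vectors that are spherical outside $S$,
$$M(s)=\frac{L^S(s,\mu\times\tau)\,L(s-\frac12,\mu\times\sigma)\,L^S(2s,\mu,r_G)}{L^S(s+1,\mu\times\tau)\,L^S(s+\frac32,\mu\times\sigma)\,L^S(2s+1,\mu,r_G)}\ \bigotimes_{v\in S}\frac{M_v(s)}{L(s-\frac12,\mu_v\times\sigma_v)} .$$
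The middle factor of the numerator is the complete $L$-function. It has a pole at $s=\frac12$, and so does the third factor. The first is non-zero there. So the scalar has a double pole. We obtain a contradiction once we show that each local operator is holomorphic and non-zero at $s=\frac12$.

The representation $\Pi_v$ is the image of $A:\sigma_v[\frac12]\rtimes\pi'_v\to\sigma_v[-\frac12]\rtimes\pi'_v$. So $M_v(s)$ is the restriction of a product $M_3M_2M_1$, where:

- $M_1$ moves $\mu_v[s]$ past $\sigma_v[-\frac12]$;
- $M_2$ changes $\mu_v[s]\rtimes\pi'_v$ into $\mu_v[-s]\rtimes\pi'_v$;
- $M_3$ moves $\mu_v[-s]$ back to the left.

The operator $M_3/L(s-\frac12,\mu_v\times\sigma_v)$ is holomorphic and invertible at $s=\frac12$. Indeed, up to a unit it is a normalized operator between tempered representations of a general linear group. The operators $M_1$ and $M_2$ converge at $s=\frac12$. Finally, $M_2M_1\circ(1\rtimes A)$ is the convergent standard intertwining operator
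$$\mu_v[\tfrac12]\times\sigma_v[\tfrac12]\rtimes\pi'_v\longrightarrow\sigma_v[-\tfrac12]\times\mu_v[-\tfrac12]\rtimes\pi'_v ,$$
which is non-zero. So $M_2M_1$ is non-zero on $\mu_v[\frac12]\rtimes\Pi_v$. $\square$

### 5.3. End of the proof

By Lemma 5.2, $\Pi_0$ is a cuspidal representation of $G$ with parameter $\tau$. The space $\Pi$ consists of residues of Eisenstein series induced from the $\sigma_j$ and $\Pi_0$. Since $B_\rho\ne0$ on $\Pi$, Lemma 3.3(i) gives $B_\rho\neq0$ on $\Pi_0$. Hence $m(\Pi_{0,v},\rho_v)=1$ for all $v$. By 1.3(3), $\Pi_0\simeq\pi$, and by multiplicity one $\Pi_0=\pi$. So $\mathcal P\ne0$.

Conversely, a non-zero period gives non-zero local invariant forms, and it gives $L(\frac12,\tau\times\sigma)\neq0$ by Lemma 3.3(ii). This proves Theorem 1.

For the Corollary, suppose that $L(\frac12,\tau\times\sigma)\ne0$. Then all the root numbers $\epsilon(\frac12,\tau_i\times\sigma_j)$ equal $1$. By 1.3(1) and (3), the locally distinguished pairs are therefore the components of a pair of cuspidal representations ([GGP1], §26). Theorem 1 applies to this pair. The converse is part of Theorem 1. $\square$
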